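\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm, right=3.2cm, bottom=4cm]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\B{\mathcal{B}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\one{\mathbf{1}}
\renewcommand{\d}{\text{\rm d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Sharp Kunze--Stein inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E30, 43A15, 43A90}
\keywords{Kunze--Stein phenomenon, optimal constants, extremizers, Harish-Chandra function, tempered representations, approximate subgroups.}

\begin{document}

\begin{abstract}
Let $G$ be a noncompact connected semisimple Lie group with finite center, and let $1<p<2$. We study the best constant in the Kunze--Stein inequality
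$$\|F*h\|_{L^2(G)}\leq {\bf C}_p\,\|F\|_{L^p(G)}\,\|h\|_{L^2(G)}.$$
We prove that: (i) extremizers $F$ exist for every $p$; (ii) for all $p$ in an interval $(1,p_0(G))$ one has ${\bf C}_p=\|\Xi\|_{L^{p'}(G)}$, where $\Xi$ is the Harish-Chandra function; (iii) in this interval the extremizers are exactly the nonzero multiples of the two-sided translates of $\Xi^{p'-1}$. The rank of $G$ is arbitrary and no invariance is imposed on $F$ or $h$. It follows that, for large $q$, no matrix coefficient of unit vectors in a tempered representation has larger $L^q$-norm than $\Xi$. The main tool is a trace inequality that charges an extremizer for each symmetry it breaks.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a sharp convolution inequality in noncommutative harmonic analysis. On a semisimple Lie group, convolution with any $L^p$ function, $1<p<2$, is bounded on $L^2$. We ask for the best constant in this estimate and for the functions that attain it. The results and the notation come first, and earlier work is discussed in \S\ref{History}.

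\subsection{Main results}
Throughout, $G$ is a noncompact connected semisimple Lie group with finite center, $K$ is a maximal compact subgroup, and $n=\dim G/K$. We fix a Haar measure $\d x$ and write $|E|$ for the measure of $E\subset G$. The exponents $1<p<2$ and $2<q<\infty$ are always related by $1/p+1/q=1$.

Write $\lambda(F)$ for the operator $h\mapsto F*h$ on $L^2(G)$. The theorem of Kunze and Stein \cite{KS60}, proved in this generality by Cowling \cite{Co78}, states that
\begin{equation}\label{KS}
\|\lambda(F)\|\leq {\bf C}_p\,\|F\|_{L^p(G)}.
\end{equation}
We let ${\bf C}_p$ be the smallest admissible constant, and we call $F\neq0$ an \emph{extremizer} if it gives equality. Both sides of \eqref{KS} are unchanged when $F(x)$ is replaced by a two-sided translate $F(axb)$, with $a,b\in G$.

Let $P$ be a minimal parabolic subgroup, and let $\nu$ be the $K$-invariant probability measure on $\B=G/P$. The group acts unitarily on $L^2(\B)=L^2(\B,\nu)$ by
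$$\pi(x)f(\zeta)=\Big(\frac{\d (x_*\nu)}{\d\nu}(\zeta)\Big)^{1/2}f(x^{-1}\zeta).$$
We write $c_{f,g}(x)=\langle\pi(x)f,g\rangle$ for the matrix coefficients and $G_f=\{x\in G:\pi(x)f=f\}$ for the stabilizer of $f$. The Harish-Chandra function is $\Xi=c_{\one,\one}$. As we recall in \S\ref{Prelim},
\begin{equation}\label{Dual}
{\bf C}_p=\sup\big\{\|c_{f,g}\|_{L^q(G)}\,:\ f,g\geq0,\ \|f\|_{L^2(\B)}=\|g\|_{L^2(\B)}=1\big\}.
\end{equation}
A pair $(f,g)$ attaining this supremum is called an \emph{extremal pair}. The choice $f=g=\one$ gives ${\bf C}_p\geq\|\Xi\|_q$, and $\|\Xi\|_q$ is the classical best constant for $K$-bi-invariant $F$. The question is whether functions without symmetry can do better.

We first settle the existence problem, in the whole range of exponents.

\begin{theorem}\label{Thm1}
Let $1<p<2$.
\begin{itemize}
\item[(i)] There exist an extremal pair for \eqref{Dual} and an extremizer for \eqref{KS}.
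\item[(ii)] Suppose that $F_j\geq0$, $\|F_j\|_p=1$ and $\|\lambda(F_j)\|\to{\bf C}_p$. Then there are $a_j,b_j\in G$ such that a subsequence of the functions $F_j(a_j\,\cdot\,b_j)$ converges in $L^p(G)$ to an extremizer.
\end{itemize}
\end{theorem}

The next result bounds the amount of symmetry that an extremal pair can break.

\begin{theorem}\label{Thm2}
Let $q>4$, let $(f,g)$ be an extremal pair, and put $c=c_{f,g}$. Then
\begin{equation}\label{Trace}
\int_G c(x)^{q-2}\,\d x\ \geq\ \Big(1+\frac{\dim G/G_f}{q-1}\Big)\int_G c(x)^{q}\,\d x.
\end{equation}
The same holds with $G_g$ in place of $G_f$.
\end{theorem}

For $c=\Xi$, the ratio of the two integrals in \eqref{Trace} is $1+n/q+o(1/q)$. On the other hand, $\dim G/G_f\geq n+1$ unless $f$ is a translate of $\one$. Iterating this gain of one dimension leads to our main result.

\begin{theorem}\label{Thm3}
There is $q_0=q_0(G)<\infty$ such that, whenever $q>q_0$,
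$${\bf C}_p=\|\Xi\|_{L^q(G)}.$$
For these exponents, $F$ is an extremizer of \eqref{KS} if and only if
$$F(x)=z\,\Xi(axb)^{q-1}\quad\text{a.e.}$$
for some $z\in\C\setminus\{0\}$ and $a,b\in G$.
\end{theorem}

\noindent{\sc Remark:} Formula \eqref{Threshold} below expresses an admissible $q_0$ in terms of integrals of $\Xi$ and any upper bound for the Kunze--Stein constant at a single exponent. We do not evaluate it numerically. For $2<q\leq q_0$ we prove that the best constant is attained, but we do not determine its value.

\smallskip

Recall that a unitary representation $\sigma$ of $G$ is \emph{tempered} if $\|\sigma(F)\|\leq\|\lambda(F)\|$ for all $F\in C_c(G)$.

\begin{corollary}\label{Cor4}
Let $q>q_0$, and let $\xi,\eta$ be unit vectors in a tempered representation $\sigma$. Then
$$\int_G|\langle\sigma(x)\xi,\eta\rangle|^q\,\d x\ \leq\ \int_G\Xi(x)^q\,\d x.$$
Equality holds if and only if $\langle\sigma(x)\xi,\eta\rangle=z\,\Xi(axb)$ for some $|z|=1$ and $a,b\in G$.
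\end{corollary}

\subsection{Some historical background}\label{History}
Kunze and Stein \cite{KS60} discovered \eqref{KS} on ${\rm SL}(2,\R)$. Herz \cite{He70} introduced the majorization principle behind \eqref{Dual}, and Cowling \cite{Co78} proved the general case. The optimal function spaces were later found in real rank one: see \cite{Co97} for the Lorentz space version and Ionescu \cite{Io00} for the endpoint $p=2$. These refinements do not give the value of the constant.

The closest predecessors of Corollary \ref{Cor4} are two majorizations by $\Xi$. Cowling, Haagerup and Howe \cite{CHH88} bound a tempered coefficient of $K$-finite unit vectors pointwise by $\Xi$, times a factor that grows with the dimensions of the $K$-spans of the vectors. That factor disappears if one takes the root mean square of the coefficient over $K\times K$; see \cite{Co22}. Since $q>2$, neither statement yields the $L^q$ bound with constant one.

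As for exact constants, Beckner \cite{Be97} used rearrangement on the hyperbolic plane to obtain sharp inequalities connected with ${\rm SL}(2,\R)$. Van Haastrecht and Zhang \cite{HZ} proved sharp $L^q$ bounds for coefficients of holomorphic discrete series when $q$ is an even integer. Wu and Yang \cite{WY1,WY2} recently found the best constants in the Hausdorff--Young and Young inequalities on semisimple groups; the exponents of \eqref{KS} lie outside the range of Young's inequality. We know of no earlier determination of ${\bf C}_p$, for any $1<p<2$, on groups such as ${\rm SU}(2,1)$ or ${\rm SL}(3,\R)$.

Our proofs borrow several ideas. Theorem \ref{Thm1} follows the missing mass method of Lieb \cite{Li83} and Brezis--Lieb \cite{BL83}, and the localization that this method needs comes from Tao's noncommutative Balog--Szemer\'edi--Gowers theorem \cite{Ta08}. Slicing a product set along a non-unimodular subgroup is a device from the nonabelian Brunn--Minkowski theory; see \cite{JTZ23}. The use of the joint spectral radius to find almost fixed points in a symmetric space appears in work of Breuillard and Fujiwara \cite{BF21}. Estimate \eqref{Affine} is a local form of the orthogonality relations for the $ax+b$ group \cite{DM76}. In Theorem \ref{Thm2}, eigenvalues are counted by a trace, as in the Birman--Schwinger bound.

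\section{Existence of extremizers}

This section is devoted to Theorem \ref{Thm1}.

\subsection{Preliminaries}\label{Prelim}
Let $\g=\mathfrak k\oplus\p$ be the Cartan decomposition of the Lie algebra of $G$, and let $D=\dim\g$. We use the structure theory in \cite{Kn02} freely. In particular, $K$ is connected and acts transitively on $\B$, and every compact subgroup of $G$ lies in a conjugate of $K$.

\begin{lemma}[The boundary representation]\label{Herz}
Let $F\in L^1(G)$. Then $\pi(F)=\int_G F(x)\pi(x)\,\d x$ is a compact operator, and
\begin{equation}\label{Majorization}
\|\pi(F)\|\leq\|\lambda(F)\|\leq\|\pi(|F|)\|.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality holds because $P$ is amenable, and the second is Herz's majorization principle; see \cite{He70,Co97}. Each $K$-type has finite multiplicity in $L^2(\B)$, so $\pi(F)$ has finite rank when $F$ is $K$-finite. Such $F$ are dense in $L^1(G)$.
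\end{proof}

By \eqref{KS} and density, the lemma remains true for $F\in L^p(G)$. Since $\langle\pi(F)f,g\rangle=\int_G F\,c_{f,g}$ and $|c_{f,g}|\leq c_{|f|,|g|}$, identity \eqref{Dual} follows by duality. We set
$$S(q):={\bf C}_p^{\,q},\qquad\text{so that}\qquad\int_G|c_{f,g}|^q\leq S(q)\,\|f\|^q\|g\|^q\quad(q>2).$$
Each $c_{f,g}$ is uniformly continuous and lies in $L^q(G)$, so it vanishes at infinity. We also record that
\begin{equation}\label{Symmetries}
c_{f,g}(axb)=c_{\pi(b)f,\,\pi(a^{-1})g}(x)\qquad\text{and}\qquad c_{g,f}(x)=\overline{c_{f,g}(x^{-1})}.
\end{equation}

For $M\geq1$, an \emph{$M$-approximate subgroup} is a nonempty, open, relatively compact set $H=H^{-1}\subset G$ such that $H^2$ is covered by at most $M$ left translates of $H$. Such a set satisfies $|H^m|\leq M^{m-1}|H|$ for all $m\geq1$. We need two published results.

\begin{lemma}[{Tao \cite[Theorem 5.4]{Ta08}}]\label{Tao}
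For every $\kappa>0$ there is $M\geq1$ with the following property. If $E\subset G$ is nonempty, open and relatively compact, and $\|1_E*1_{E^{-1}}\|_2^2\geq\kappa|E|^3$, then $|E\cap zH|\geq|E|/M$ for some $z\in G$ and some $M$-approximate subgroup $H$.
\end{lemma}

\begin{lemma}[Berger--Wang \cite{BW92}]\label{BW}
Let $\Sigma$ be a bounded set of $D\times D$ matrices, let $\Sigma^m$ be the set of products of $m$ elements of $\Sigma$, and let $r(\cdot)$ denote the spectral radius. Then
$$\lim_{m\to\infty}\ \sup_{w\in\Sigma^m}\|w\|^{1/m}=\limsup_{m\to\infty}\ \sup_{w\in\Sigma^m}r(w)^{1/m}.$$
\end{lemma}

\subsection{Approximate subgroups are bounded up to conjugation}

\begin{lemma}\label{Bounded}
For every $M\geq1$ there is a compact set $U_M\subset G$ such that each $M$-approximate subgroup is contained in $yU_My^{-1}$ for some $y\in G$.
\end{lemma}

\begin{proof}
Let $H$ be an $M$-approximate subgroup.

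\smallskip
\noindent\emph{Step 1: spectral radii.} We claim that
\begin{equation}\label{Radius}
r(\Ad s)\,|H|\leq|HsH^2|\qquad(s\in G).
\end{equation}
For $t\in\R$, let $\g_t\subset\g$ be the sum of the generalized eigenspaces of $\Ad s$ for the eigenvalues of modulus $e^t$. Then $[\g_t,\g_{t'}]\subset\g_{t+t'}$. The map that acts as $t$ on $\g_t$ is therefore a derivation, and so it equals ${\rm ad}\,Y$ for some $Y\in\g$. Since ${\rm ad}\,Y$ is diagonalizable over $\R$, the subalgebra $\mathfrak q=\bigoplus_{t\geq0}\g_t$ is parabolic (possibly all of $\g$). Its normalizer $Q$ has Lie algebra $\mathfrak q$, contains $s$, and satisfies $G=KQ$.

With a suitably normalized right Haar measure $m_Q$ on $Q$, every open set $A\subset G$ satisfies
$$|A|=\int_K m_Q(A_k)\,\d k,\qquad\text{where }A_k=\{u\in Q:ku\in A\};$$
see \cite[Theorem 8.32]{Kn02}. Left translation by $u\in Q$ multiplies $m_Q$ by $\Delta(u)=|\det(\Ad u|_{\mathfrak q})|$. The function $\Delta$ is a character of $Q$, and $\Delta(s)\geq r(\Ad s)$ by the choice of $\mathfrak q$.

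If $H_k\neq\emptyset$, pick $u\in H_k$. Then
$$k\,(usu^{-1})H_k=(ku)\,s\,(ku)^{-1}\,kH_k\subset HsH^2.$$
Hence $m_Q((HsH^2)_k)\geq\Delta(s)\,m_Q(H_k)$ for every $k$, and integration over $K$ gives \eqref{Radius}.

\smallskip
\noindent\emph{Step 2: an almost invariant Euclidean norm.} For $s\in H^m$, \eqref{Radius} gives $r(\Ad s)\leq M^{m+2}$. Apply Lemma \ref{BW} to $\Sigma=\Ad(H)$. Starting from any norm $|\cdot|$ on $\g$, we may then define, following \cite{RS60}, a finite norm
$$N(v)=\sup_{m\geq0}\ \sup_{w\in\Sigma^m}(2M)^{-m}|wv|,$$
where $\Sigma^0=\{I\}$. It satisfies $N(\Ad(s)v)\leq2M\,N(v)$ for $s\in H$. By John's ellipsoid theorem there is a Euclidean norm on $\g$ in which $\Ad s$ and $\Ad s^{-1}$ have operator norm at most $2M\sqrt D$, for all $s\in H$.

\smallskip
\noindent\emph{Step 3: projection to $G/K$.} The Euclidean norms on $\g$ form the symmetric space ${\rm GL}(D,\R)/{\rm O}(D)$. This is a Hadamard manifold on which $G$ acts by isometries. By Step 2, it contains a point that every $s\in H$ moves by at most $R=R(M,D)$.

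Let $o$ be the norm defined by the Killing form and the Cartan involution. The orbit $G\cdot o=\exp(\p)\cdot o$ is closed and totally geodesic. The nearest point projection onto it is $G$-equivariant and $1$-Lipschitz \cite[Chapters II.2 and II.10]{BH99}. Thus some point $y\cdot o$ is also moved by at most $R$ under $H$. We may take $U_M=\{x\in G:{\rm dist}(x\cdot o,o)\leq R\}$, which is compact because $G=\exp(\p)K$.
\end{proof}

\subsection{Localizing a large matrix coefficient}

\begin{lemma}\label{Inverse}
Let $q>2$ and $\delta>0$. There are a compact set $U\subset G$ and $\varepsilon>0$ with the following property. If $f,g\geq0$ are unit vectors and $\|c_{f,g}\|_q\geq\delta$, then
$$\int_U c_{f,g}(axb)\,\d x\geq\varepsilon\qquad\text{for some }a,b\in G.$$
\end{lemma}

\begin{proof}
Write $c=c_{f,g}$ and $\tilde q=(q+2)/2\in(2,q)$. Define $\eta>0$ by $\eta^{q-\tilde q}S(\tilde q)=\delta^q/2$. The set $E=\{c>\eta\}$ is open and relatively compact. We have $\int_{G\setminus E}c^q\leq\delta^q/2$ and $c\leq1$, so $|E|\geq\delta^q/2$.

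Put $w=1_E*1_{E^{-1}}$, so that $\|w\|_1=|E|^2$. The inequalities of Cauchy--Schwarz and H\"older give
\begin{align*}
\eta^2|E|^2&\leq\Big\langle f,\int_E\pi(x^{-1})g\,\d x\Big\rangle^2\leq\int_E\int_E c_{g,g}(yx^{-1})\,\d x\,\d y\\
&=\int_G c_{g,g}\,w\ \leq\ S(4)^{1/4}\,\|w\|_1^{1/2}\,\|w\|_2^{1/2}.
\end{align*}
Therefore $\|w\|_2^2\geq\eta^8|E|^4/S(4)\geq\kappa|E|^3$, with $\kappa=\eta^8\delta^q/(2S(4))$.

By Lemmas \ref{Tao} and \ref{Bounded}, there are $M=M(\kappa)$ and $y,z\in G$ such that $|E\cap zyU_My^{-1}|\geq|E|/M$. The conclusion holds with $U=U_M$, $a=zy$, $b=y^{-1}$ and $\varepsilon=\eta\delta^q/(2M)$.
\end{proof}

\subsection{Local compactness}
For a compact set $U\subset G$, consider the seminorm
$$N_U(f)=\sup_{\|g\|\leq1}\|c_{f,g}\|_{L^2(U)}\ \leq\ |U|^{1/2}\|f\|.$$
By \eqref{Symmetries}, we have $N_{aU}=N_U$ for all $a\in G$.

\begin{lemma}\label{Local}
If $f_j\to0$ weakly in $L^2(\B)$, then $N_U(f_j)\to0$.
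\end{lemma}

\begin{proof}
For $X\in\g$ and $0<\tau\leq1/9$, let $\mathcal A_X=\tau^{-1}\int_0^\tau\pi(\exp tX)\,\d t$. This is a contraction.

\smallskip
\noindent\emph{Step 1: one direction.} Suppose that $[Y,X]=X$ for some $Y\in\g$. We show that
\begin{equation}\label{OneDirection}
N_U(f-\mathcal A_Xf)\leq C\,\tau^{1/4}\,\|f\|,
\end{equation}
with $C$ independent of $f$ and $\tau$.

Write $\pi(\exp tX)=\int_\R e^{it\xi}\,\d\mathcal E(\xi)$ by the spectral theorem. Put $\mu_{f,g}=\langle\mathcal E(\cdot)f,g\rangle$ and $\mu_f=\mu_{f,f}$, so that $|\mu_{f,g}|(I)^2\leq\mu_f(I)\mu_g(I)$ for every interval $I$. Let $I_k=[k,k+1)$. Majorizing $1_{[0,1]}$ by a nonnegative integrable function whose Fourier transform is supported in $[-1,1]$, we obtain
$$\int_0^1\Big|\int_\R e^{it\xi}\,\d\mu(\xi)\Big|^2\d t\leq C\sum_{k\in\Z}|\mu|(I_k)^2$$
for every finite complex measure $\mu$.

Set $\gamma_{s,t}=\exp(sY)\exp(tX)$ and $g_s=\pi(\exp(-sY))g$. Then $c_{f,g}(\gamma_{s,t})=\int e^{it\xi}\,\d\mu_{f,g_s}(\xi)$. The relation $\Ad(\exp sY)X=e^sX$ gives $\mu_{g_s}(I)=\mu_g(e^{-s}I)$.

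Assume now that $\mu_f$ is supported in $\{|\xi|\geq R\}$, with $R\geq3$. If $\mu_f(I_k)>0$, then $I_k$ is at distance at least $R-1$ from the origin. For each $\xi\in\R$, the set $\{s:e^s\xi\in I_k\}$ then has length at most $1/(R-1)$. Hence
\begin{equation}\label{Affine}
\int_0^1\!\!\int_0^1|c_{f,g}(\gamma_{s,t})|^2\,\d t\,\d s\leq C\sum_{k}\mu_f(I_k)\int_\R\mu_g(e^{-s}I_k)\,\d s\leq\frac{C}{R-1}\,\|f\|^2\|g\|^2.
\end{equation}
Let $U'$ be the compact set $\bigcup_{0\leq s,t\leq1}U\gamma_{s,t}^{-1}$. For all $0\leq s,t\leq1$ we have
$$\int_U|c_{f,g}(x)|^2\,\d x\leq\int_{U'}|c_{f,\,\pi(x^{-1})g}(\gamma_{s,t})|^2\,\d x.$$
Averaging in $s,t$ and using \eqref{Affine}, we find that $N_U(f)^2\leq C|U'|\,\|f\|^2/(R-1)$ for such $f$.

Finally, $I-\mathcal A_X$ is a spectral multiplier bounded in modulus by $\min\{2,\tau|\xi|\}$. Split an arbitrary $f$ spectrally at $|\xi|=R=\tau^{-1/2}$. The low part contributes at most $|U|^{1/2}\tau^{1/2}\|f\|$ to the left side of \eqref{OneDirection}, and the high part at most $C\tau^{1/4}\|f\|$. This proves \eqref{OneDirection}.

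\smallskip
\noindent\emph{Step 2: all directions.} The set of $X$ covered by Step 1 is $\Ad$-invariant and contains the restricted root vectors. Its span is therefore an ideal that contains every noncompact simple ideal of $\g$. If $X$ belongs to a compact ideal, then $\exp tX$ acts trivially on $\B$ and $\mathcal A_X=I$. Thus $\g$ has a basis $X_1,\dots,X_D$ of vectors satisfying \eqref{OneDirection}.

Put $\mathcal A=\mathcal A_{X_1}\cdots\mathcal A_{X_D}$. From
$$I-\mathcal A=\sum_{i=1}^D(I-\mathcal A_{X_i})\,\mathcal A_{X_{i+1}}\cdots\mathcal A_{X_D}$$
we get $N_U(f-\mathcal Af)\leq C\tau^{1/4}\|f\|$. The map $(t_1,\dots,t_D)\mapsto\exp(t_1X_1)\cdots\exp(t_DX_D)$ is a diffeomorphism near the origin. For small $\tau$, it follows that $\mathcal A=\pi(\chi)$ with $\chi\in L^1(G)$, and so $\mathcal A$ is compact by Lemma \ref{Herz}. Consequently $\limsup_jN_U(f_j)\leq C\tau^{1/4}\sup_j\|f_j\|$, and we let $\tau\to0$.
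\end{proof}

\subsection{Conclusion}
Let $F_j$ be as in part (ii) of Theorem \ref{Thm1}. Such sequences exist, because $\|\lambda(F)\|\leq\|\lambda(|F|)\|$ by \eqref{Majorization}. Choose unit vectors $f_j,g_j\geq0$ with $\int_GF_j\,c_{f_j,g_j}\to{\bf C}_p$. Then $\|c_{f_j,g_j}\|_q\to{\bf C}_p$.

By Lemma \ref{Inverse} and \eqref{Symmetries}, after translating $F_j$, $f_j$ and $g_j$ we may assume that $\langle\pi(1_U)f_j,g_j\rangle\geq\varepsilon$ for all large $j$. Pass to a subsequence with weak limits $f,g\geq0$. Since $\pi(1_U)$ is compact, $\langle\pi(1_U)f,g\rangle\geq\varepsilon$. In particular $f\neq0$ and $g\neq0$.

Write $c_{f_j,g_j}=u_j+v_j$, with $u_j=c_{f,g_j}$ and $v_j=c_{f_j-f,g_j}$. Both sequences are bounded in $L^q(G)$, and $|v_j|\leq2$. We claim that
\begin{equation}\label{Cross}
\int_G\big(|u_j|^{q-1}|v_j|+|u_j|\,|v_j|^{q-1}\big)\longrightarrow0.
\end{equation}
Fix $\eta>0$ and let $\Omega_j=\{|u_j|>\eta\}$. By H\"older's inequality, the integral in \eqref{Cross} is at most
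$$C\,\|u_j\|_{L^q(G\setminus\Omega_j)}+C\,\|v_j\|_{L^q(\Omega_j)},$$
with $C$ independent of $j$ and $\eta$. With $\tilde q=(q+2)/2$ as before, the first norm is at most $(\eta^{q-\tilde q}S(\tilde q))^{1/q}$.

To estimate the second norm, choose a compact symmetric neighborhood $V$ of the identity such that $\|\pi(y)f-f\|\leq\eta/2$ for $y\in V$. Then $|u_j|\geq\eta/2$ on $xV$ for every $x\in\Omega_j$. A family of disjoint sets $xV$ with $x\in\Omega_j$ thus has at most $m=(2/\eta)^qS(q)/|V|$ members. Taking a maximal family, we see that $\Omega_j$ is covered by at most $m$ left translates of $V^2$. Lemma \ref{Local} now gives
$$\int_{\Omega_j}|v_j|^q\leq2^{q-2}\,m\,N_{V^2}(f_j-f)^2\longrightarrow0.$$
Since $\eta$ is arbitrary, \eqref{Cross} follows.

We have $|u+v|^q\leq|u|^q+|v|^q+C(|u|^{q-1}|v|+|u||v|^{q-1})$ for real $u,v$, and $\|f_j-f\|^2\to1-\|f\|^2$. Hence \eqref{Cross} yields
$$S(q)=\lim_{j\to\infty}\int_G|u_j+v_j|^q\leq S(q)\Big(\|f\|^q+\big(1-\|f\|^2\big)^{q/2}\Big).$$
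As $q>2$ and $f\neq0$, this forces $\|f\|=1$, so $f_j\to f$ in norm. By \eqref{Symmetries} the roles of $f_j$ and $g_j$ can be exchanged, and $g_j\to g$ in norm as well.

Thus $c_{f_j,g_j}\to c_{f,g}$ in $L^q(G)$, and $(f,g)$ is an extremal pair. Moreover $\int_GF_j\,c_{f,g}\to{\bf C}_p=\|c_{f,g}\|_q$. By the uniform convexity of $L^p(G)$, the sequence $F_j$ converges in $L^p(G)$ to $(c_{f,g}/{\bf C}_p)^{q-1}$, and this limit is an extremizer. The proof of Theorem \ref{Thm1} is complete.

\section{A trace inequality for extremal pairs}

We turn to Theorem \ref{Thm2}. By \eqref{Symmetries}, it is enough to treat $G_f$.

\subsection{The linearized equation}
We work in the real Hilbert space $\mathcal H=L^2(\B;\R)$, keeping $g$ fixed. Let $T:\mathcal H\to L^q(G)$ be the bounded operator $Tv=c_{v,g}$, and define $\Phi:\mathcal H\to\mathcal H$ by
$$\Phi(v)=S(q)^{-1}\,T^*\big(|Tv|^{q-2}\,Tv\big).$$
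The map $u\mapsto|u|^{q-2}u$ is of class $C^1$ from $L^q(G)$ to $L^p(G)$, so $\Phi$ is of class $C^1$.

By the Lagrange multiplier rule, every maximizer $v$ of $\|Tv\|_q$ on the unit sphere satisfies $\Phi(v)=v$. This applies to $f$. It also applies to each $\pi(y)f$, because $T\pi(y)f$ is a right translate of $Tf=c$. Hence
\begin{equation}\label{Orbit}
\Phi(\pi(y)f)=\pi(y)f\qquad(y\in G).
\end{equation}

The derivative of $\Phi$ at $f$ is $(q-1)A$, where $A$ is the nonnegative self-adjoint operator given by
$$\langle Av,v\rangle=\frac1{S(q)}\int_Gc(x)^{q-2}\,\langle v,\pi(x^{-1})g\rangle^2\,\d x.$$
Sum this identity over an orthonormal basis of $\mathcal H$. Since $\|\pi(x^{-1})g\|=1$, Parseval's identity gives
\begin{equation}\label{TraceA}
\tr A=\frac1{S(q)}\int_Gc(x)^{q-2}\,\d x.
\end{equation}
This is finite because $q-2>2$. In particular, $A$ is compact. Note also that $Af=\Phi(f)=f$.

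\subsection{Counting eigenvalues}
Let $\mathcal N=\ker((q-1)A-I)$, a finite dimensional space, and let $\Pi$ be the orthogonal projection onto $\mathcal N$. We claim that
\begin{equation}\label{Count}
\dim\mathcal N\geq\dim G/G_f.
\end{equation}
Formally, this follows by differentiating \eqref{Orbit} in $y$. The following argument needs no smoothness of $f$.

The map $\Psi(v)=\Phi(v)-v+\Pi v$ has derivative $(q-1)A-I+\Pi$ at $f$. This operator is the identity on $\mathcal N$, and it preserves $\mathcal N^\perp$ and is injective there. Being a compact perturbation of $-I$, it is invertible. By the inverse function theorem, $\Psi$ is injective near $f$.

On the orbit of $f$ we have $\Psi=\Pi$, by \eqref{Orbit}. Therefore $yG_f\mapsto\Pi\,\pi(y)f$ is a continuous injective map from a neighborhood of the base point of the manifold $G/G_f$ into $\mathcal N$. Brouwer's invariance of domain gives \eqref{Count}.

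The nonnegative operator $A$ thus has the eigenvalue $1$, and also the eigenvalue $1/(q-1)$ with multiplicity at least $\dim G/G_f$. It follows that
$$\tr A\geq1+\frac{\dim G/G_f}{q-1}.$$
Together with \eqref{TraceA} and $S(q)=\int_Gc^q$, this proves Theorem \ref{Thm2}.

\section{Large exponents}

Here we prove Theorem \ref{Thm3} and Corollary \ref{Cor4}.

\subsection{Preliminaries}
We call a vector \emph{spherical} if it equals $\pi(y)\one$ for some $y\in G$. Spherical vectors are strictly positive on $\B$.

\begin{lemma}[The dimension gap]\label{Gap}
Let $f\geq0$ be a unit vector. Then $G_f$ is compact. If $f$ is not spherical, then $\dim G/G_f\geq n+1$.
\end{lemma}

\begin{proof}
The function $c_{f,f}$ equals $1$ on the closed subgroup $G_f$ and vanishes at infinity. Hence $G_f$ is compact, and $G_f\subset yKy^{-1}$ for some $y$. If $\dim G/G_f\leq n$, then $G_f=yKy^{-1}$, because $K$ is connected. In that case $\pi(y^{-1})f$ is a nonnegative $K$-invariant unit vector, so it equals $\one$.
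\end{proof}

\begin{lemma}[Moments of $\Xi$]\label{Moments}
Let $I(q)=\int_G\Xi^q$. As $q\to\infty$,
$$\frac{I(q-2)}{I(q)}=1+\frac nq+o\Big(\frac1q\Big).$$
\end{lemma}

\begin{proof}
The stabilizer $G_\one$ is compact and contains $K$, so it equals $K$. Consequently $0<\Xi<1$ off $K$, and the quadratic form $\mathcal Q(X)=\|\d\pi(X)\one\|^2$ is positive definite on $\p$. Since $\one$ is a smooth real vector and $\d\pi(X)$ is skew-symmetric,
$$\Xi(\exp(X)k)=1-\tfrac12\mathcal Q(X)+O(|X|^3)\qquad(X\in\p,\ k\in K).$$
In these coordinates $\d x=j(X)\,\d X\,\d k$, where $j$ is continuous and positive and $\d k$ has mass one.

Outside any neighborhood of $K$ we have $\sup\Xi<1$. Since $\Xi\in L^3(G)$, this region contributes an exponentially small amount to $I(q)$ and to $I(q-2)$. Near $K$ we substitute $X=Z/\sqrt q$. Dominated convergence gives
\begin{align*}
q^{n/2}\,I(q)&\longrightarrow j(0)\int_\p e^{-\mathcal Q(Z)/2}\,\d Z,\\
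q^{n/2+1}\int_G\Xi^{q-2}(1-\Xi^2)&\longrightarrow j(0)\int_\p\mathcal Q(Z)\,e^{-\mathcal Q(Z)/2}\,\d Z.
\end{align*}
The second limit is $n$ times the first, because $\dim\p=n$.
\end{proof}

\subsection{Descent in the exponent}
For $q>2$ put $\varrho(q)=S(q)/I(q)\geq1$. We say that $q$ is \emph{exceptional} if there is an extremal pair at this exponent in which $f$ or $g$ is not spherical. Extremal pairs exist by Theorem \ref{Thm1}, so \eqref{Symmetries} shows that
\begin{equation}\label{NonExc}
\varrho(q)=1\qquad\text{if $q$ is not exceptional.}
\end{equation}

If $q>4$ is exceptional, then Theorem \ref{Thm2} and Lemma \ref{Gap} give
$$\Big(1+\frac{n+1}{q-1}\Big)S(q)\leq S(q-2).$$
Equivalently,
\begin{equation}\label{Step}
\varrho(q)\leq\theta(q)\,\varrho(q-2),\qquad\text{where }\ \theta(q)=\frac{q-1}{q+n}\cdot\frac{I(q-2)}{I(q)}.
\end{equation}
By Lemma \ref{Moments}, $\theta(q)=1-1/q+o(1/q)$. Fix $q_1>4$ such that $\theta(q)\leq1-1/(2q)$ for all $q\geq q_1$, and set
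\begin{equation}\label{Threshold}
q_0=(q_1+2)\,L^4,\qquad\text{where }\ L=\frac{S(q_1-2)}{I(q_1)}\geq1.
\end{equation}
The functions $S$ and $I$ are nonincreasing, so $\varrho\leq L$ on $[q_1-2,q_1]$.

Suppose that $q>q_1$ is exceptional. Then \eqref{Step} gives $\varrho(q-2)>1$, and so $q-2$ is exceptional by \eqref{NonExc}. We may therefore iterate \eqref{Step} until the exponent $q-2m$ falls in $(q_1-2,q_1]$. Using $1-\frac1{2t}\leq\exp\big(-\frac14\int_t^{t+2}\frac{\d s}s\big)$, we obtain
$$1\leq\varrho(q)\leq L\prod_{i=0}^{m-1}\Big(1-\frac1{2(q-2i)}\Big)\leq L\,\Big(\frac{q_1+2}{q+2}\Big)^{1/4}.$$
Hence $q+2\leq q_0$.

We conclude that no $q>q_0$ is exceptional. For such $q$, every extremal pair consists of spherical vectors, and ${\bf C}_p=\|\Xi\|_q$.

\subsection{The extremizers}
Let $q>q_0$. For $F=\Xi^{q-1}$ we have $\langle\pi(F)\one,\one\rangle=\|\Xi\|_q\|F\|_p$. This function is therefore an extremizer, and so are the nonzero multiples of its translates.

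Conversely, let $F$ be an extremizer with $\|F\|_p=1$. By \eqref{Majorization}, $\|\pi(|F|)\|={\bf C}_p$. The operator $\pi(|F|)$ is compact and preserves positivity, so there are unit vectors $f,g\geq0$ with $\int_G|F|\,c_{f,g}={\bf C}_p$. Then $(f,g)$ is an extremal pair and equality holds in H\"older's inequality. Hence
$$|F(x)|=\big(\Xi(axb)/{\bf C}_p\big)^{q-1}\quad\text{a.e.}$$
for some $a,b\in G$. In particular $F\neq0$ a.e., and $F\in L^1(G)$ because $q-1>2$.

It remains to show that the phase $\omega=F/|F|$ is constant. Write $F^*(x)=\overline{F(x^{-1})}$ and consider the integrable functions
$$w=|F^**F|\ \leq\ w_0=|F|^**|F|.$$
By \eqref{Majorization}, ${\bf C}_p^2=\|\lambda(F^**F)\|\leq\|\pi(w)\|$. Choose unit vectors $u,v\geq0$ with $\langle\pi(w)u,v\rangle=\|\pi(w)\|$. Then
$${\bf C}_p^2\leq\int_Gw\,c_{u,v}\leq\int_Gw_0\,c_{u,v}=\big\langle\pi(|F|)u,\pi(|F|)v\big\rangle\leq{\bf C}_p^2,$$
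so equality holds throughout. In particular $\|\pi(|F|)u\|={\bf C}_p$, which makes $(u,\pi(|F|)u/{\bf C}_p)$ an extremal pair. Thus $u$ is spherical, and likewise $v$. It follows that $c_{u,v}>0$ everywhere, and therefore $w=w_0$ a.e.

Now $F^**F(x)=\int_G\overline{F(y)}F(yx)\,\d y$. Equality in the triangle inequality shows that, for almost every $x$, there is a unimodular number $\chi(x)$ such that
$$\omega(yx)=\chi(x)\,\omega(y)\qquad\text{for a.e. }y.$$
The elements $x$ with this property form a subgroup of full measure, which must be all of $G$, and $\chi$ is a homomorphism. A connected semisimple group equals its commutator subgroup, so $\chi\equiv1$. Then $\omega$ is invariant under right translations, and hence constant a.e. This proves Theorem \ref{Thm3}.

\subsection{Tempered representations}
Let $\psi(x)=\langle\sigma(x)\xi,\eta\rangle$ be as in Corollary \ref{Cor4}. For $F\in C_c(G)$,
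$$\Big|\int_GF\psi\Big|\leq\|\sigma(F)\|\leq\|\lambda(F)\|\leq\|\Xi\|_q\,\|F\|_p.$$
By duality, $\|\psi\|_q\leq\|\Xi\|_q$. By density, $|\int_GF\psi|\leq\|\lambda(F)\|$ for all $F\in L^p(G)$.

If $\|\psi\|_q=\|\Xi\|_q$, it follows that $F=\overline\psi\,|\psi|^{q-2}$ is an extremizer of \eqref{KS}. Theorem \ref{Thm3} and the continuity of $\psi$ give $\psi(x)=z\,\Xi(axb)$, and a comparison of norms gives $|z|=1$. The converse is clear, and Corollary \ref{Cor4} is proved.

\end{document}
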